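\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Cs}{\C^{\times}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\MC}{\mathcal{M}_C}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\Bh}{\widehat{B}}
\newcommand{\Sb}{\overline{S}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
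\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Normalized leaf closures of Coulomb branches are virtual Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalization of the closure of any symplectic leaf of any Braverman--Finkelberg--Nakajima Coulomb branch is a finite quotient of the Coulomb branch of a virtual representation. The new roots and weights are obtained by restricting the old ones to a subspace. This answers a question of Nakajima, provided virtual representations are allowed.
\end{abstract}

\maketitle

\section{Introduction}

Fix a connected complex reductive group $G$, with coweight lattice $\Lambda$, Cartan subalgebra $\ft$ and Weyl group $W$, and a representation $N$ of $G$. The Coulomb branch $\MC(G,N)$ of \cite{BFN} is a normal affine Poisson variety with an integrable system $\varpi \colon \MC(G,N) \to \ft/W$. Nakajima asked in \cite[Question~2.1]{Nak} whether it has finitely many symplectic leaves, and whether these leaves are again Coulomb branches. As he explains, the second question should be read as asking for a finite birational morphism from a Coulomb branch onto each leaf closure. The first question was settled by Bellamy \cite{Bel}, who proved that $\MC(G,N)$ has symplectic singularities.

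For quivers of finite ADE type and of affine type A, the leaves are described in terms of smaller Coulomb branches in \cite{MW,NT}. Such a description is also the premise of quiver subtraction in physics \cite{CH}, and there are analogous results for Calogero--Moser spaces \cite{Mak,BMS}. For general $(G,N)$, Webster \cite{Web2} has shown that every leaf $S$ dominates the image in $\ft/W$ of a flat $F$ of the weight arrangement, and that $\dim S = 2 \dim F$. He also reduces the labelling of leaves, and their transverse slices, to zero-dimensional leaves of smaller theories. These results are obtained near the generic point of $F$. In this note we describe the whole of the closure $\Sb$.

For a virtual character $\nu = \sum n_\chi e^\chi$ with rational weights $\chi$, set
\[
\Delta_\nu(\lambda) = \tfrac12 \sum_\chi n_\chi |\chi(\lambda)|.
\]
Thus $\Delta = \Delta_{N - \g}$ is the usual monopole degree. Write $\nu \sim \nu'$ if, for every open ray, the sum of $n_\chi \chi$ over the weights on that ray is the same for $\nu$ and $\nu'$. For example, $e^0 \sim 0$ and $e^{k\chi} \sim k e^\chi$ for $k > 0$. The Coulomb branch $\MC(H,V)$ of a suitable virtual representation $V$ is defined by an explicit formula in Definition~\ref{defn:virtual}.

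\begin{thm}\label{thm:main}
Let $S$ be a symplectic leaf of $\MC(G,N)$, lying over the flat $F$. There exist a connected reductive group $H$ with Cartan subalgebra $F$, a virtual representation $V$ of $H$ and a finite group $\Gamma$ such that the normalization of $\Sb$ is isomorphic, as a Poisson variety, to $\MC(H,V)/\Gamma$, and
\begin{equation}\label{eq:restrict}
V - \h \ \sim \ (N - \g)|_F .
\end{equation}
The map $\varpi$ sends $\Sb$ onto the image of $F$, with all fibres of dimension $\dim F$.
\end{thm}

No assumption is made on $(G,N)$; it may be good, ugly or bad. The coweight lattice $\Lambda_S$ of $H$ is commensurable with $\Lambda \cap F$, and $\Gamma = W_S/W_H$ for a subgroup $W_S$ of $N_W(F)/Z_W(F)$. Both $\Lambda_S$ and $W_S$ are read off at the generic point of $F$, and then \eqref{eq:restrict} determines $H$ and $V$. Example~\ref{ex:virtual} shows that $V$ need not be equivalent to a representation. We prove the theorem for the leaves of all the varieties $\MC(H,V)/\Gamma$, so it can be iterated.

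Our first corollary is that the monopole formula of \cite{CHZ} holds for leaves. The characters $\epsilon_\lambda$ in it record the action of $W_S$ on monomials; see \eqref{eq:affine}.

\begin{cor}\label{cor:monopole}
If $\Delta(\lambda) > 0$ for all $\lambda \neq 0$, then the normalization of $\Sb$ has Hilbert series
\[
\sum_{\lambda \in \Lambda_S/W_S} \frac{q^{\Delta(\lambda)}}{|W_{S,\lambda}|} \sum_{w \in W_{S,\lambda}} \frac{\epsilon_\lambda(w)}{\det_F(1 - qw)},
\]
where $W_{S,\lambda}$ is the stabilizer of $\lambda$ and linear functions on $\ft$ have degree one.
\end{cor}

\begin{cor}\label{cor:AD}
The codimension two singularities of the normalization of any leaf closure are of type A or D. Hence type E occurs at no level of the Hasse diagram of a Coulomb branch.
\end{cor}

\begin{cor}\label{cor:fixed}
The conclusions of Theorem~\ref{thm:main} hold with $\Sb$ replaced by any irreducible component of the fixed locus of any closed subgroup of the topological symmetry group $\Hom(\pi_1(G),\Cs)$.
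\end{cor}

The left side of \eqref{eq:restrict} can be negative only along a root system. This is an obstruction to the existence of leaves, which applies in particular to bad theories. Here is an instance.

\begin{cor}\label{cor:bounds}
Let $G = G_1 \times G_2$, where $G_1$ is $\mathrm{GL}(Q)$, $\mathrm{Sp}(Q)$ or $\mathrm{SO}(Q)$. Let
$N = (Q \otimes N_1) \oplus (Q^* \otimes N_2) \oplus N_3$,
where the $N_i$ are arbitrary representations of $G_2$. If $\MC(G,N)$ has a zero-dimensional leaf, then $\dim N_1 + \dim N_2$ is at least $2\dim Q$, $\dim Q$ or $\dim Q - 2$ respectively.
\end{cor}

The theorem takes the leaf as given. We do not determine in general which flats carry leaves, and we do not address the parts of Nakajima's question on slices and Higgs branches.

The proof has two steps. First, we show that a symplectic variety birational to a finite quotient of $\ft \times T^\vee$ can be recognized as a Coulomb branch from the leading terms of its functions. Secondly, we compute these leading terms for a leaf closure. For the second step we use an idea of Webster \cite[Lemmas~2.7 and~3.2]{Web2}: in the associated graded algebra, monopole operators act on a Poisson ideal by translations. He uses this to bound $\dim S$. Applied over every point of $F$, it shows that all components of $\Sb$ at infinity dominate $F$, so leading terms can be computed generically.

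\section{The proof}

\subsection{Virtual representations}

Let $\Lambda$ be any lattice, of rank $r$. Put $\ft = \Lambda \otimes \C$, $T^\vee = \Spec \C[\Lambda]$ and $\K = \C(\ft)[\Lambda]$. Elements of $\K$ are written $f = \sum f_\lambda z^\lambda$. In dual coordinates, the symplectic form $\omega = \sum dt_i \wedge d\log z_i$ on $\ft \times T^\vee$ gives the bracket
\[
\{ f z^\lambda, g z^\mu \} = (f \partial_\lambda g - g \partial_\mu f) z^{\lambda + \mu}, \qquad f, g \in \C(\ft).
\]
By a \emph{finite affine group} we mean a finite subgroup $W \subset \mathrm{GL}(\Lambda)$, together with an action on the algebra $\C[\Lambda]$ of the form
\begin{equation}\label{eq:affine}
w(z^\lambda) = \epsilon_\lambda(w) z^{w\lambda}, \qquad \epsilon_\lambda(w) \in \Cs .
\end{equation}
It acts on $\K$ and preserves $\omega$.

For a prime divisor $D \subset \ft$, let $\cO_D$ be the local ring of $\ft$ along $D$. Given $\nu = \sum n_\chi e^\chi$, with $n_\chi \in \Z$ and $\chi \in \Lambda^*_\Q$, put
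\[
\phi_D(\lambda) = \sum_{\ker \chi = D} n_\chi \max(0, -\chi(\lambda)).
\]
Knowing all the $\phi_D$ is the same as knowing $\nu$ up to $\sim$. When the weights are integral, we put
\[
c_\lambda = \prod_{\chi(\lambda) < 0} \chi^{-n_\chi \chi(\lambda)}, \qquad r_\lambda = c_\lambda z^\lambda,
\]
so that $\ord_D c_\lambda = \phi_D(\lambda)$.

\begin{defn}\label{defn:virtual}
A \emph{datum} $(H,V,W)$ consists of:
\begin{enumerate}
\item a connected reductive group $H$ with coweight lattice $\Lambda$;
\item a virtual character $V = \sum n_\chi e^\chi$ whose weights are primitive in $\Lambda^*$ and not proportional to roots, with $n_\chi + n_{-\chi} \ge 0$ for all $\chi$;
\item a finite affine group $W$ that contains the Weyl group $W_H$ with its usual action, preserves $V$ and the root datum, and permutes the monomials $z^{\alpha^\vee}$.
\end{enumerate}
Its \emph{character} is $\nu = V - \h$. Let
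\[
R_D = \begin{cases}
\cO_D[\Lambda]\bigl[(z^{\alpha^\vee} - 1)/\alpha\bigr] & \text{if $D = \ker \alpha$ for a root $\alpha$,} \\
\{ f \in \K : \ord_D f_\lambda \ge \phi_D(\lambda) \text{ for all } \lambda \} & \text{otherwise,}
\end{cases}
\]
and set $\Ah = \bigcap_D R_D$ and $A = \Ah^W$. We call $\Spec A$ a \emph{virtual Coulomb branch}. If $W = W_H$ it is denoted $\MC(H,V)$. In general it equals $\MC(H,V)/\Gamma$, where $\Gamma = W/W_H$.
\end{defn}

The inequality in (2) says that $\phi_D$ is convex in the second case, so $R_D$ is a normal ring. Describing Coulomb branches by conditions in codimension one goes back to \cite{BFM} and \cite[\S5]{BFN}; see also \cite{Tel,Kly}. Bielawski and Foscolo \cite{BF} have attached varieties to virtual representations using $W$-Hilbert schemes. We prove directly what we need.

\subsection{Monopole operators}

Given $W$ and $\nu$, choose a finite $W$-stable multiset $\Sigma$ of non-zero rational weights, spanning $\ft^*$, with two properties. It contains a multiple of each non-zero weight of $\nu$, and each fixed space $\ft^w$ is a \emph{flat}, that is, an intersection of hyperplanes $\ker \chi$ with $\chi \in \Sigma$. The closed faces of this real arrangement will be called \emph{cones}. If $w$ preserves a cone then it fixes a point of its relative interior, and hence the whole cone. Put
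\[
\|\lambda\| = \sum_{\chi \in \Sigma} |\chi(\lambda)|, \qquad \|f\| = \max \{ \|\lambda\| : f_\lambda \ne 0 \}.
\]
We have $\|\lambda + \mu\| = \|\lambda\| + \|\mu\|$ exactly when $\lambda$ and $\mu$ lie in a common cone. Distinct conjugates of $\lambda$ under a Weyl group contained in $W$ never lie in a common cone. So every point of their convex hull, other than these conjugates, has norm less than $\|\lambda\|$.

The norm defines a filtration on $\K$. In $\gr \K$, the product $z^\lambda z^\mu$ is $z^{\lambda + \mu}$ if $\lambda, \mu$ lie in a common cone, and zero otherwise. Since $\|\{f,g\}\| \le \|f\| + \|g\|$, the bracket passes to $\gr \K$.

We say that $f \in \K$ is \emph{$n$-bounded} if $\|f\| \le n$ and $\ord_D f_\lambda \ge \phi_D(\lambda)$ for all $D$ and all $\lambda$ of norm $n$.

\begin{lem}\label{lem:integral}
Suppose that $\|f\| \le n$ and $f^m + b_1 f^{m-1} + \cdots + b_m = 0$, where $b_i$ is $in$-bounded. Then $f$ is $n$-bounded.
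\end{lem}

\begin{proof}
Let $\sigma$ be a maximal cone. Take the terms of norm $mn$ in the equation, and apply the projection $\gr \K \to \C(\ft)[\Lambda \cap \sigma]$, which is a ring homomorphism. As $\phi_D$ is linear on $\sigma$, the function $g \mapsto \min_\lambda (\ord_D g_\lambda - \phi_D(\lambda))$ is a valuation on the target. It is non-negative on the coefficients of the resulting monic equation, and hence on its root.
\end{proof}

\begin{lem}\label{lem:root}
Let $s \in W$ be a reflection, $s\lambda = \lambda - \alpha(\lambda)\alpha^\vee$, with $\alpha \in \Lambda^*$ and $\alpha^\vee \in \Lambda$. Let $D = \ker \alpha$ and $R = \cO_D[\Lambda][y]$, where $y = (z^{\alpha^\vee} - a)/\alpha$ and $a \in \Cs$. For each $\lambda \in \Lambda$,
\[
\min \{ \ord_D f_\lambda : f \in R, \ \|f\| \le \|\lambda\| \} = -|\alpha(\lambda)|.
\]
\end{lem}

\begin{proof}
Replacing $(\alpha, \alpha^\vee, a)$ by $(-\alpha, -\alpha^\vee, a^{-1})$ if necessary, assume that $n = \alpha(\lambda) \ge 0$. The value $-n$ is attained by $z^{s\lambda} y^n$. For the lower bound, $R$ is graded by $\Lambda/\Z\alpha^\vee$, so we may assume that $f$ is supported on $\lambda + \Z\alpha^\vee$. On this line the norm is $s$-invariant and strictly increases away from $D$. So $f$ is supported between $s\lambda$ and $\lambda$, and $f = z^{s\lambda} p(y)$ with $p \in \C(\ft)[y]$ of degree at most $n$. As $f \in R$, some $(a + \alpha y)^m p(y)$ lies in $\cO_D[y]$. By Gauss's lemma $p \in \cO_D[y]$, so $f_\lambda \in \alpha^{-n}\cO_D$.
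\end{proof}

For a datum $(H,V,W)$, scale $\Sigma$ to be integral and let $E = \bigoplus_\lambda \C[\ft] r_\lambda \subset \gr \K$. This is a finitely generated $W$-stable subalgebra, because $c_\lambda c_\mu = c_{\lambda + \mu}$ for $\lambda, \mu$ in a common cone. For such $\lambda, \mu$ we also have $\partial_\lambda \log c_\mu = \partial_\mu \log c_\lambda$. So $E$ is a Poisson subalgebra, with
\begin{equation}\label{eq:Ebracket}
\{r_\lambda, r_\mu\} = 0, \qquad \{r_\lambda, g\} = r_\lambda \partial_\lambda g \qquad (\lambda, \mu \in \Lambda, \ g \in \C[\ft]).
\end{equation}
The construction in the next proof is modelled on Webster's extended category \cite{Web1}.

\begin{prop}\label{prop:gr}
For any datum, $\gr A = E^W$.
\end{prop}

\begin{proof}
On a root hyperplane $\phi_D = -|\alpha|$. So Lemma~\ref{lem:root} and the definition of $R_D$ give $\gr A \subset E^W$. For the converse, by averaging it is enough to find, for $\lambda \in \Lambda$ and $g \in \C[\ft]$, an element of $\Ah$ with leading term $\sum_{w \in W_H} w(g r_\lambda)$.

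In $\Lambda \otimes \mathbb{R}$, consider the \emph{matter walls} $\chi = k + \frac12$ and the \emph{root walls} $\alpha = k$. Here $k \in \Z$, $\chi$ is a weight of $V$ and $\alpha$ is a root. For $\eta$ on no matter wall, put $M_\eta = \bigcap_D z^{\eta_D} R_D$. If $D$ is the kernel of a weight $\chi$ of $V$, then $\eta_D \in \Lambda$ is any point with $|\chi(\eta - \eta_D)| < \frac12$; for other $D$ it is arbitrary. The choices do not affect $M_\eta$, and $M_\mu = z^\mu \Ah$ for $\mu \in \Lambda$. There are two operations.

(i) Suppose that $\eta'$ is obtained from $\eta$ by crossing one matter wall, with the primitive weight $\chi$ increasing. Then $\chi^{n_\chi} M_\eta \subset M_{\eta'}$, because $\chi^{n_\chi} z^{-\mu} \in R_{\ker \chi}$ when $\chi(\mu) = 1$.

(ii) Suppose that $\alpha(\eta) = k \in \Z$. Then $\alpha^{-1}(1 - z^{k\alpha^\vee} s_\alpha)$ preserves $M_\eta$. Indeed, $z^{k\alpha^\vee} s_\alpha$ reflects exponents in the wall $\alpha = k$, so it preserves $M_\eta$. It also acts trivially on $R_{\ker \alpha}/(\alpha)$, since $z^{\alpha^\vee} = 1$ in this ring and $s_\alpha$ fixes its generators.

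Move along the segment from $\delta - \varepsilon\lambda$ to $\delta - (1 - \varepsilon)\lambda$, where $\varepsilon > 0$ is small and $\delta$ is generic and much smaller. Walls are met one at a time. There are $|\chi(\lambda)|$ matter walls for each pair $\pm\chi$, and $\alpha(\lambda) - 1$ root walls for each root with $\alpha(\lambda) > 0$. Let $\ell$ be the total number of these root walls. Start with $1 \in M_0$ and apply (i) or (ii) at each wall. The result is some $f \in M_{-\lambda}$, so $u = z^\lambda f \in \Ah$. Expand the operators (ii). The term in which no reflection is used contributes $\pm r_\lambda \prod_{\alpha(\lambda) > 0} \alpha$ to $u$.

We claim that the exponent $\mu$ of any other term of $f$ satisfies $\|\mu + \lambda\| < \|\lambda\|$. Let $\Pi$ be the convex hull of $W_H\lambda$. The root walls we cross pass through points $-\theta_j\lambda$ with $0 < \theta_1 \le \theta_2 \le \cdots < 1$. The condition $\mu + \theta\lambda \in \theta\Pi$ is preserved when $\theta$ increases, and when $\mu$ is reflected in a wall through $-\theta\lambda$. Hence $\mu + \lambda \in \Pi$ at the end. Next, count the root walls strictly separating the current exponent from the moving point. This number starts at zero. At a root wall it increases by at most one if we do not reflect, and is unchanged if we do. So for our term it ends below $\ell$. If $\mu + \lambda$ were in $W_H\lambda$, then $\ell$ root walls would strictly separate $\mu$ from $-\lambda$, and so from the end point. Thus $\mu + \lambda \notin W_H\lambda$, which proves the claim.

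Choose positive roots making $\lambda$ dominant. The operator $h \mapsto \sum_{w \in W_H} w(h/\prod_{\alpha > 0}\alpha)$ is a composite of operators (ii) with $\eta = 0$. Apply it to $\pm g u \prod_{\alpha > 0, \, \alpha(\lambda) = 0} \alpha$ to get the required element.
\end{proof}

We recall Bellamy's criterion \cite[Lemma~2.1]{Bel}. A normal Poisson variety, non-degenerate on its smooth locus, has symplectic singularities if it admits a birational Poisson morphism to a variety with symplectic singularities.

\begin{prop}\label{prop:sympl}
A virtual Coulomb branch $X$ is an affine variety with symplectic singularities, and so has finitely many leaves. The map $\varpi \colon X \to \ft/W$ is surjective.
\end{prop}

\begin{proof}
The algebra $A$ is normal, and it is finitely generated by Proposition~\ref{prop:gr}. The same proposition shows that $\Ah^{W_H}$ is free over $\C[\ft]^{W_H}$, so $\varpi$ is surjective. Clearing denominators gives $\Ah \otimes \cO_D = R_D$. As $\Ah$ is the intersection of these localizations, every prime divisor of $\Spec \Ah$ appears in some $\Spec R_D$.

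The substitutions $z^\lambda \mapsto \chi^{m\chi(\lambda)} z^\lambda$, with $m \in \Z$, preserve $\omega$. If $D$ is not a root hyperplane, then in codimension one $\Spec R_D$ is covered by copies of $\Spec \cO_D[\Lambda]$ twisted by such substitutions. So $\omega$ is symplectic there, and no non-trivial element of $W$ fixes a divisor pointwise. If $D = \ker \alpha$, then $\Spec R_D$ is a chart of the blow-up of a smooth centre of codimension two. Thus $\omega$ is regular, and $\omega^r$ has a simple zero along $\{\alpha = 0\}$, the fixed locus of $s_\alpha$. So $\omega$ descends to a symplectic form on the quotient. It follows that $\omega$ is symplectic on the smooth locus of $X$.

Finally, $\Ah$ contains the algebra $\C[\MC(T,V)]$, where $T \subset H$ is the maximal torus. The substitutions above change $(n_\chi, n_{-\chi})$ by $(-m, m)$, so we can make all multiplicities non-negative. Hence $\MC(T,V)$ is isomorphic to an ordinary abelian Coulomb branch \cite[\S4]{BFN}. By \cite{Bel} and \cite[Proposition~2.4]{Bea}, the quotient $\MC(T,V)/W$ has symplectic singularities. Now apply Bellamy's criterion to $X \to \MC(T,V)/W$. Finiteness of the set of leaves is \cite[Theorem~2.3]{Kal}.
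\end{proof}

\subsection{A recognition criterion}

In this subsection $W$ is any finite affine group, and $\nu$ may have rational weights.

\begin{prop}\label{prop:recognize}
Let $B$ be a normal finitely generated algebra with $\C[\ft]^W \subset B \subset \K^W$, which spans $\K^W$ over $\C(\ft)^W$. Assume that:
\begin{enumerate}
\item[(a)] $\omega$ is symplectic on the smooth locus of $\Spec B$;
\item[(b)] every prime divisor of $\Spec B$ has image of codimension at most one in $\ft/W$;
\item[(c)] every non-zero $b \in B$ is $\|b\|$-bounded;
\item[(d)] every lattice point in the interior of a maximal cone has a positive multiple $\lambda$ for which there is $b \in B$ with $\|b\| = \|\lambda\|$ and $\ord_D b_\lambda = \phi_D(\lambda)$ for all $D$.
\end{enumerate}
Then, after a translation of $T^\vee$, $B$ is the algebra of a datum $(H,V,W)$ with $V - \h \sim \nu$.
\end{prop}

\begin{proof}
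Let $\Bh$ be the integral closure of $B$ in $\K$. It is a normal ring, finite over $B$, with $\Bh^W = B$ and $\Bh \otimes \C(\ft) = \K$. Lemma~\ref{lem:integral}, applied to the polynomials $\prod_w (x - wf)$, shows that $\Bh$ satisfies (c). By (b), it is the intersection of the rings $\Bh_D = \Bh \otimes \cO_D$. Fix $D$ and an equation $\pi$ for it. The ring $\Bh_D$ is cut out of $\K$ by the valuations of the prime divisors of $\Spec \Bh$ dominating $D$. There is at least one, since $\pi^{-1} \notin \Bh_D$ by (c).

We first classify these divisors. Let $P$ be one, with valuation $v$ and ramification index $e$ over $\Spec B$. Its inertia group fixes $D$ pointwise. So either $e = 1$, or $e = 2$ and the inertia group is generated by a reflection $s$ with mirror $D$. By (a), $\omega$ is regular along $P$ and $\omega^r$ vanishes to order $e - 1$. Up to a unit of $\cO_D$, the form $\omega^r/\pi$ is a product of regular and logarithmic $1$-forms. It therefore has at most a simple pole, so $v(\pi) \le e$. If $e = 2$, then $s\pi = -\pi$ forces $v(\pi)$ to be odd. Thus $v(\pi) = 1$ in all cases.

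Define $\xi \in \Lambda^*$ by $\xi(\lambda) = v(z^\lambda)$, and put $u^\lambda = \pi^{-\xi(\lambda)} z^\lambda$. The $u^\lambda$ are units along $P$, and
\[
\omega = \sum dt_i \wedge d\log u_i + d\xi \wedge d\log \pi .
\]
The residue along $P$ must vanish, so $\xi$ is constant on $D$. In particular $s\xi = -\xi$ whenever $D$ is the mirror of a reflection $s$. The valuation $v$ has a centre on the regular scheme $\Spec \cO_D[u^\lambda : \lambda \in \Lambda]$, on which $\omega^r$ vanishes nowhere. Its discrepancy there is $e - 1$. A divisor whose centre on a smooth variety has codimension $c$ has discrepancy at least $c - 1$, with equality only for the blow-up of the centre; see \cite[\S2.3]{KM}. This leaves two possibilities.
\begin{itemize}
\item If $e = 1$, then $v(f) = v_\xi(f) := \min_\lambda (\ord_D f_\lambda + \xi(\lambda))$.
\item If $e = 2$, then $s$ fixes $v$ and hence $\xi$, so $\xi = 0$. The centre has codimension two in $\ft \times T^\vee$ and is fixed pointwise by $s$. So $P$ is obtained by blowing up $D \times C$, for a component $C$ of $(T^\vee)^s$.
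\end{itemize}

Suppose that some $v_\xi$ occurs. If divisors of the second kind also occur, then so does $v_{s\xi} = v_{-\xi}$. The conditions $v_{\pm\xi}(f) \ge 0$ force $f \in \cO_D[\Lambda]$, so the second kind imposes nothing new. Therefore
\[
\Bh_D = \{ f : \ord_D f_\lambda \ge \psi(\lambda) \text{ for all } \lambda \},
\]
where $\psi$ is the maximum of the functions $-\xi$ that occur. Now (c) gives $\psi \ge \phi_D$, and (d) gives $\psi \le \phi_D$ by homogeneity and continuity. So $\phi_D = \psi$ is convex and integer valued on $\Lambda$. If it is non-zero, then $D = \ker \chi$ with $\chi$ primitive, and
\[
\phi_D = m_\chi \max(0, -\chi) + m_{-\chi} \max(0, \chi), \qquad m_{\pm\chi} \in \Z, \quad m_\chi + m_{-\chi} \ge 0 .
\]
Let $V$ be the sum of $m_\chi e^\chi + m_{-\chi} e^{-\chi}$ over all such $D$.

Suppose instead that only the second kind occurs. Let $\beta$ generate the kernel of $1 + s$ on $\Lambda$. Then $(1 - s)\Lambda$ is $\Z\beta$ or $2\Z\beta$, and $(T^\vee)^s$ is accordingly a fibre of $z^\beta$ or of $z^{2\beta}$. So the union of the components $C$ that occur is $\{z^{\alpha^\vee} = a_\alpha\}$, where $\alpha^\vee \in \{\beta, 2\beta\}$ and $(1 - s)\Lambda \subset \Z\alpha^\vee$. Define $\alpha \in \Lambda^*$ by $s\lambda = \lambda - \alpha(\lambda)\alpha^\vee$. Then
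\[
\Bh_D = \cO_D[\Lambda]\bigl[(z^{\alpha^\vee} - a_\alpha)/\alpha\bigr].
\]
By (c), (d) and Lemma~\ref{lem:root}, $\phi_D = -|\alpha|$.

The group $W$ preserves $\Bh$. So it preserves $V$, and permutes the pairs $\pm(\alpha, \alpha^\vee)$ and the functions $(z^{\alpha^\vee}/a_\alpha)^{\pm 1}$. As $W$ contains the corresponding reflections, these pairs form the root datum of a connected reductive group $H$. The simple coroots are linearly independent, so after a translation $a_\alpha = 1$ for all simple $\alpha$. The simple reflections then fix $1 \in T^\vee$. Hence $W_H$ acts in the usual way, and all $a_\alpha = 1$. Thus $(H,V,W)$ is a datum with $V - \h \sim \nu$, and $\Bh_D = R_D$ for all $D$.
\end{proof}

\subsection{Coulomb branches}

We use the following facts from \cite[\S\S5--6]{BFN}. The algebra $\C[\MC(G,N)]$ is finitely generated, normal and flat over $\C[\ft]^W$, and its bracket is non-degenerate on the smooth locus. Localization to torus fixed points, followed by forgetting $N$, is a Poisson embedding into $\K^W$. It becomes an isomorphism over the generic point of $\ft/W$. The algebra is spanned by dressed monopole operators, indexed by a dominant $\lambda$ and $g \in \C[\ft]^{W_\lambda}$. By \cite[\S4(vi), \S6(i)]{BFN}, their images are
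\[
\pm \sum_{w \in W/W_\lambda} w(g r_\lambda) + \cdots ,
\]
where $r_\lambda$ is formed from $\nu = N - \g$. The omitted exponents lie in the convex hull of $W\lambda$ but not in $W\lambda$, so they have smaller norm. Thus (a)--(d) hold, and we obtain:

\begin{lem}\label{lem:BFN}
$\MC(G,N)$ is a virtual Coulomb branch, whose character is equivalent to $N - \g$.
\end{lem}

If no non-zero weight of $N$ is proportional to a root, the datum has $H = G$ and $V \sim N$. So the notation of Definition~\ref{defn:virtual} agrees with that of \cite{BFN}.

\subsection{Leaf closures}

Let $X = \Spec A$ be any virtual Coulomb branch, with group $W$ and character $\nu$, and take $\Sigma$ integral. Let $S$ be a leaf, $\p$ the prime Poisson ideal of $\Sb$, and $B = A/\p$. Give $B$ the quotient filtration. Choose an irreducible component $Y$ of the preimage of $\overline{\varpi(S)}$ in $\ft$, and put $d = \dim Y$.

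\begin{lem}\label{lem:fibres}
Every fibre of $\Spec \gr B \to \ft/W$ has dimension at most $d$. The same is true of $\Sb \to \ft/W$, and so $\dim S \le 2d$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:gr}, it suffices for the first claim to bound the fibres over $\ft$ of the zero set of $I = E \cdot \gr \p$. This set lies over $WY$. Since $\gr \p$ is a Poisson ideal of $E^W$, the ideal $I$ is stable under brackets with $E^W$.

The variety $\Spec E$ is the union of strata $\ft \times T_\sigma$, one for each cone $\sigma$, where $T_\sigma$ is a torus of dimension $\dim \sigma$. On this stratum $r_\lambda$ is invertible if $\lambda \in \sigma$, and zero otherwise. Let $\lambda$ be a sufficiently divisible lattice point in the relative interior of $\sigma$. Then $r_\lambda$ is $W_\lambda$-invariant and $W\lambda \cap \sigma = \{\lambda\}$. So $\sum_{w \in W/W_\lambda} w(r_\lambda) \in E^W$ restricts to $r_\lambda$ on the stratum. By \eqref{eq:Ebracket}, the restriction of $I$ to the stratum is stable under $\partial_\lambda$. Its zero set is therefore stable under translation by the span of $\sigma$. If it is non-empty, then $WY$ contains a translate of this span, so $\dim T_\sigma \le d$.

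For the second claim, note that $\gr(B/\mathfrak{m}B)$ is a quotient of $\gr B/\mathfrak{m}\gr B$ for each maximal ideal $\mathfrak{m}$ of $\C[\ft]^W$.
\end{proof}

Next we describe $\Sb$ over the generic point of $Y$. For ordinary Coulomb branches this is essentially contained in \cite[\S3]{Web2}. Let $F$ be the smallest flat containing $Y$, and $W'$ its pointwise stabilizer. Let $U \subset \ft$ be the complement of those hyperplanes of $\Sigma$ that do not contain $F$; it meets $Y$. Points of $U$ have stabilizers inside $W'$. So $U/W' \to \ft/W$ is \'etale, and the base change of $\ft$ along it is $W \times^{W'} U$. Consequently, for every $n$,
\begin{equation}\label{eq:basechange}
A_{\le n} \otimes_{\C[\ft]^W} \C[U]^{W'} = \bigl(\Ah_{\le n} \otimes_{\C[\ft]} \C[U]\bigr)^{W'} .
\end{equation}
Let $X' = \Spec A'$ be the virtual Coulomb branch with group $W'$, obtained by keeping only the roots and weights that vanish on $F$. By \eqref{eq:basechange}, $X$ and $X'$ have the same base change $\Spec A_U$ to $U/W'$.

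Fix a rational $W$-invariant inner product, and let $\pr \colon \ft \to F$ be the orthogonal projection. Let $\Lambda_0$ be the finite index sublattice of $\lambda \in \Lambda \cap F$ for which $z^\lambda$ is $W'$-invariant. These $z^\lambda$ are units of $A'$. Write $k$ for the function field of $\overline{\varpi(S)}$.

\begin{lem}\label{lem:generic}
We have $Y = F$ and $\dim S = 2d$. There are a lattice $\Lambda_0 \subset \Lambda_S \subset \pr(\Lambda)$, a finite affine group $W_S \subset N_W(F)/W'$ for this lattice, and a Poisson homomorphism
\[
\rho \colon A_U \to \K_S := \C(F)[\Lambda_S]
\]
that identifies $B \otimes k$ with $\K_S^{W_S}$. On $\C[U]^{W'}$ it is restriction to $F$, and $\rho(z^\lambda) = z^\lambda$ for $\lambda \in \Lambda_0$.
\end{lem}

\begin{proof}
Choose a component of the preimage of $\Sb$ in $\Spec A_U$, and let $\Spec B'$ be its closure in $X'$. This is a Poisson subvariety of dimension $\dim S$. It lies over $F$, because the other conjugates of $F$ miss $U$.

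For $\lambda \in \Lambda_0$, the derivation $\partial_\lambda = z^{-\lambda}\{z^\lambda, -\}$ acts on $B'$. It is locally nilpotent, since coefficients of elements of $A'$ have poles only on hyperplanes containing $F$. View $\C[F]$ inside $A'$ by means of $\pr$. Linear functions on $F$ are slices for these commuting derivations, so $B' = \C[F] \otimes C$, where $C$ is their common kernel. In particular $Y = F$.

Brackets with linear functions on $F$ grade $A'$, and hence the domain $C$, by $\pr(\Lambda)$. Every homogeneous element of $C$ has a power in $C_0[\Lambda_0]$. So $\dim S = 2d + \dim C_0$, and Lemma~\ref{lem:fibres} gives $C_0 = \C$. It follows that the non-zero homogeneous elements of $C$ are units. Thus $C = \C[\Lambda_S]$ for a lattice $\Lambda_S$, with monomials extending those of $\Lambda_0$. The bracket on $B'$ is the standard one, since this is so on $\C[F][\Lambda_0]$, over which $B'$ is algebraic. This defines $\rho$.

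The extension $\C(F)/k$ is Galois with group $N_W(F)/W'$. This group acts transitively on the components of the reduced scheme $\Spec (B \otimes \C(F))$, one of which is $\Spec \K_S$. The components are disjoint, because $\K_S$ has no non-trivial graded ideals. Hence $B \otimes k = \K_S^{W_S}$, where $W_S$ is the stabilizer of our component. The action of $W_S$ comes from that of $N_W(F)$ on $A'$. So it preserves $C$ and permutes its graded pieces, and is of the form \eqref{eq:affine}.
\end{proof}

On $\K_S$ we use the character $\nu|_F$ and the restriction of the norm. The non-zero restrictions of the elements of $\Sigma$ have the required properties for $W_S$ and $\nu|_F$. If $\lambda \in \Lambda \cap F$, then no factor of $c_\lambda$ vanishes on $F$, and $c_\lambda|_F$ is the corresponding product for $\nu|_F$.

\begin{lem}\label{lem:restrict}
If $a \in A_{\le n}$, then $\|\rho(a)\| \le n$, and the terms of $\rho(a)$ of norm $n$ are the $a_\lambda|_F \, z^\lambda$ with $\lambda \in \Lambda_0$ and $\|\lambda\| = n$. In particular, $\rho(a)$ is $n$-bounded.
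\end{lem}

\begin{proof}
Given $\mu \in \Lambda_S$, put $\xi = \sum_{\chi \in \Sigma} \sgn(\chi(\mu))\chi$. Then $\xi(\mu) = \|\mu\|$. For any $\lambda$ we have $\xi(\lambda) \le \|\lambda\|$, and equality forces $\lambda \in F$. The function $\xi$ is $W'$-invariant, so it lies in $A_U$. The bracket $\{-, \xi\}$ acts on $z^\lambda$ with eigenvalue $\xi(\lambda)$, in both $\K$ and $\K_S$, and $\rho$ respects the eigenspaces. So the coefficient of $z^\mu$ in $\rho(a)$ depends only on the terms $a_\lambda z^\lambda$ with $\xi(\lambda) = \|\mu\|$.

If $\|\mu\| > n$ there are no such terms. If $\|\mu\| = n$, they have $\lambda \in F$ and $\|\lambda\| = n$. By the grading, each of them lies in $A_U$, and only the one with $\lambda = \mu$ contributes. Its coefficient $a_\mu \in c_\mu\C[\ft]$ is regular on $U$. If $\mu \in \Lambda_0$, its image is $a_\mu|_F \, z^\mu$. Otherwise $W'$ acts on $a_\mu$ by a non-trivial character, so $a_\mu|_F = 0$. Then $\rho$ kills a power of the term, and hence the term itself.
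\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:BFN}, we may work with any virtual Coulomb branch $X$. We may assume $d > 0$. Let $\overline{B}$ be the normalization of $B$. By Lemma~\ref{lem:generic}, it lies between $\C[F]^{W_S}$ and $\K_S^{W_S}$, and spans the latter over $\C(F)^{W_S}$. We check the hypotheses of Proposition~\ref{prop:recognize} for $\nu|_F$.

The boundary of $S$ is a finite union of smaller leaves, so it has codimension at least two. This gives (a). Lemma~\ref{lem:fibres} gives (b). For (d), let $\lambda \in \Lambda_0$ be interior to a maximal cone of $F$. Its stabilizer is $W'$, so some $a \in A$ has leading term $\sum_{w \in W/W'} w(r_\lambda)$. By Lemma~\ref{lem:restrict}, $\rho(a)$ has norm $\|\lambda\|$, and its coefficient of $z^\lambda$ is $c_\lambda|_F$.

It remains to prove (c). The Rees algebra $\cR = \bigoplus_n \rho(A_{\le n})\tau^n$ is a finitely generated domain of dimension $2d + 1$, and $\cR/(\tau) = \gr B$. Each component of $\{\tau = 0\}$ has dimension $2d$. By Lemma~\ref{lem:fibres}, it must therefore dominate $\overline{\varpi(S)}$.

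Let $b \in \overline{B}$ be non-zero, and choose $m \ge 1$ such that $n = m\|b\|$ is an integer. We claim that $b^m\tau^n$ is integral over $\cR$. It is certainly integral over $\cR[\tau^{-1}] = B[\tau^{\pm 1}]$. By \eqref{eq:basechange}, the ring $\cR \cdot \C(F)$ contains $z^\lambda\tau^{\|\lambda\|}$ for every $\lambda \in \Lambda_0$. So it contains a power of each monomial of $b^m\tau^n$. As $\C(F)$ is finite over $k$, the element $b^m\tau^n$ is integral over $\cR \cdot k$. Now the valuation of any prime divisor of the normalization of $\Spec \cR$ either vanishes on $\tau$ or, by the previous paragraph, is trivial on $k$. In both cases it is non-negative on $b^m\tau^n$. This proves the claim.

A homogeneous integral equation for $b^m\tau^n$ gives a monic equation for $b^m$ whose $i$th coefficient lies in $\rho(A_{\le in})$. By Lemmas~\ref{lem:restrict} and~\ref{lem:integral}, $b$ is $\|b\|$-bounded. So (c) holds, and $\Spec \overline{B}$ is a virtual Coulomb branch with group $W_S$ and character equivalent to $\nu|_F$. The last sentence of the theorem follows from Proposition~\ref{prop:sympl} and Lemma~\ref{lem:fibres}.
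\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:monopole}]
Give $\ft^*$ degree one and $z^\lambda$ degree $\frac12\sum n_\chi\chi(\lambda)$. This grading depends only on the class of $\nu$, and $r_\lambda$ has degree $\Delta_\nu(\lambda)$. On $\MC(G,N)$ it is the usual grading. The corresponding one-parameter group rescales the bracket, so it preserves each leaf. By \eqref{eq:restrict}, the induced grading on $\overline{B}$ is the one defined by $V - \h$: the two grading derivations agree on $\C(F)[\Lambda_0]$, over which $\K_S$ is algebraic. Now apply Proposition~\ref{prop:gr} and Molien's formula.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AD}]
By Lemma~\ref{lem:generic}, a codimension two leaf of a virtual Coulomb branch lies over a hyperplane $D$. Near its generic point, the variety is \'etale locally the quotient of $\Spec R_D$ by a group of order at most two. For a root hyperplane this quotient is regular. Otherwise $\Spec R_D$ is a localization of the product of a smooth variety and a surface $xy = t^m$. So the local fundamental group of the transverse Kleinian singularity has a cyclic subgroup of index at most two. This excludes type E.
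\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
Put $X = \MC(G,N)$. Torsion is dense in a diagonalizable group, so the fixed locus equals $X^K$ for a finite subgroup $K$. By \cite[\S3(vii)]{BFN}, $X/K = \MC(\widetilde{G},N)$ for a connected finite cover $\widetilde{G}$ of $G$. Averaging over $K$ shows that $X^K \to X/K$ is a closed embedding. Its image is Poisson, because Hamiltonian vector fields of invariant functions preserve $X^K$. So each component of $X^K$ is a leaf closure in $X/K$.
\end{proof}

Below we use the local description \cite[Lemma~2.1]{Web2}: over an \'etale neighbourhood of $t \in \ft$, the variety $\MC(G,N)$ agrees with $\MC(Z_G(t), N^t)$, compatibly with the embeddings in $\K$.

\begin{proof}[Proof of Corollary~\ref{cor:bounds}]
Put $u = \dim N_1 + \dim N_2$. Replace $G_1$ by the group of the same series with rank one higher, and $Q$ by its defining representation. Let $e$ be the new coordinate coweight. Its centralizer is $G \times \Cs$ and its fixed subspace is $N$. So a zero-dimensional leaf of $\MC(G,N)$ gives a leaf $S$ of the larger Coulomb branch over $F = \C e$, with $\Lambda_S \subset \pr(\Lambda) = \Z e$. In the three cases,
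\[
\Delta(e) = u/2 - \dim Q, \qquad \Delta(e) = u - \dim Q - 2, \qquad \Delta(e) = u - \dim Q .
\]
If $H$ is a torus, then \eqref{eq:restrict} gives $\Delta(e) \ge 0$. Otherwise $H$ has a root $\alpha$ and $V = 0$, so $\Delta(e) = -|\alpha(e)| \ge -2$. This second possibility requires an element of the Weyl group sending $e$ to $-e$, so it does not occur for $\mathrm{GL}$.
\end{proof}

\begin{example}\label{ex:virtual}
Let $G = \mathrm{GL}_2 \times \mathrm{GL}_n$ with $n \ge 2$, and $N = \Hom(\C^2, \C^n) \oplus \mathfrak{gl}_n$. Use coordinates $y_1, y_2, x_1, \dots, x_n$ on $\ft$, and let $F = \{x_1 = \cdots = x_n\}$. The local model along $F$ is $(\ft \times T^\vee)/\mathfrak{S}_n$, and the fixed locus of $\mathfrak{S}_n$ gives a leaf $S$. Here $W_S = \mathfrak{S}_2$ and $\Lambda_S = \Z^2 \oplus \Z(\frac1n, \dots, \frac1n)$. With $x = nx_1$, the theorem gives
\[
H = \mathrm{GL}_2 \times \mathrm{GL}_1, \qquad V = e^{x - ny_1} + e^{x - ny_2} .
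\]
A representation of $H$ with a weight $m(x - ny_1)$, where $m \ge 1$, also has the weight $m(x - ny_1) + y_1 - y_2$. This lies on a new line, so $V$ is not equivalent to any representation. The function $\Delta_{V - \h}$ is the monopole degree of a quiver with a non-simply laced edge, as in \cite{CFHM,NW}.
\end{example}

\end{document}
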